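\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{que}[lem]{Question}
\newtheorem{rmkn}{Remark}[thm]
\newtheorem{rmk}{Remark}[lem]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ep}{\mathbf{e}_+}
\newcommand{\ex}{\mathbf{e}_\times}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Gravitational waves without tails]{Gravitational waves without tails: exact vacuum transitions between Schwarzschild spacetimes}
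\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct gravitational waves of finite duration in four spacetime dimensions. For any masses $M_->M_+\geq0$, we find a smooth vacuum metric near future null infinity which is exactly Schwarzschild of mass $M_-$ before one outgoing null cone and exactly Schwarzschild of mass $M_+$ after a later one. Thus a radiating, asymptotically flat vacuum field can be stationary both initially and finally, which settles a question going back to Bondi and Papapetrou. The construction also gives future complete spacetimes made of a flat interior, an expanding shell of gravitational waves, and a Schwarzschild exterior.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the Einstein vacuum equations
\begin{equation}\label{eve}\Ric(g)=0\end{equation}
near future null infinity. There we write the metric in the Bondi--Sachs form
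\begin{equation}\label{bs}
g=-\frac Vre^{2\beta}du^2-2e^{2\beta}du\,dr+r^2h_{AB}(d\omega^A-U^Adu)(d\omega^B-U^Bdu),
\end{equation}
where $\omega\in\Sp$, $\det h=\det q$, and $q$ is the round metric. We call $g$ \emph{regular at null infinity} if $h,\beta,U,V-r$ are smooth in $(u,1/r,\omega)$ up to $1/r=0$, with $(h,\beta,U)=(q,0,0)$ there. The radiation field of such a metric is its \emph{shear} $c=\lim_{r\to\infty}r(h-q)$. The basic examples without radiation are the Schwarzschild metrics
\[g_M=-(1-2M/r)\,du^2-2\,du\,dr+r^2q.\]

A gravitational wave scatters off the curvature of spacetime, including the curvature which it creates. One therefore expects a burst that enters a Schwarzschild region to leave a tail behind it. We show that the tail can be absent. Our main result (Theorem \ref{thm1}) gives smooth solutions to \eqref{eve} with
\begin{equation}\label{sandwich}
g=g_{M_-}\quad\text{for }u\leq-d,\qquad g=g_{M_+}\quad\text{for }u\geq0.
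\end{equation}
These are identities between metrics for all $r>R$, which is more than an agreement of expansions in $1/r$.

\subsection{Background}
Bondi \cite{Bo} first stated the loss of mass by radiation for a system which is static, then moves, and then becomes static again. The formalism of \cite{BBM,Sa} proves the mass loss formula, but it does not show that such a transition exists. Plane sandwich waves were known \cite{BPR}, but they are not asymptotically flat. The Vaidya metrics satisfy \eqref{sandwich}, but they contain null dust.

The existence of fields which are stationary initially and finally was taken up by Papapetrou \cite{Pa}; see also Hallidy--Janis \cite{HJ}. There are several reasons to doubt it. Tails appear in perturbation theory \cite{BR,CTJN}. The ten Newman--Penrose constants \cite{NP} are conserved even in the presence of radiation, so they forbid some transitions. Moreover, every coefficient in the expansion of $h$ imposes further conditions on $c$, and even if all of them hold, a remainder of size $O(r^{-\infty})$ may survive. For recent work on nonlinear tails, we refer to Luk--Oh \cite{LO} and Rostworowski \cite{Ro}.

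\subsection{Gluing constructions}
The closest rigorous results come from the gluing of initial data. Corvino \cite{Co} constructed nontrivial vacuum data which are Schwarzschild near spatial infinity. Li--Yu \cite{LY} constructed data which are flat in a ball and Kerr outside a larger ball. Gluing along a null hypersurface was developed by Aretakis--Czimek--Rodnianski \cite{ACR} and Czimek--Rodnianski \cite{CR}. It was applied to black hole formation in vacuum by Kehle--Unger \cite{KU} and, recently, by Czimek \cite{Cz}.

These theorems concern one hypersurface, and they identify the spacetime in domains of dependence. For example, a flat ball in the data produces a flat region which \emph{shrinks} at the speed of light, because the gluing region sends waves inward. In \eqref{sandwich}, the inner region \emph{expands} at the speed of light for all time. To our knowledge, the following question has remained open.

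\begin{que}\label{que}
Is there a smooth vacuum metric, regular at null infinity, which radiates during a bounded interval of retarded time and is exactly stationary before and after that interval?
\end{que}

\subsection{The main theorems}
The answer to Question \ref{que} is yes.

\begin{thm}\label{thm1}
Let $M_->M_+\geq0$. There exist $R,d>0$ and a smooth solution $g$ to \eqref{eve} of the form \eqref{bs} on $\R\times(R,\infty)\times\Sp$ which is regular at null infinity and satisfies \eqref{sandwich}.
\end{thm}

\begin{rmkn}
By the mass loss formula \eqref{massloss}, the condition $M_->M_+$ is necessary if any radiation is emitted.
\end{rmkn}

\begin{rmkn}
The shear that we construct is $C^\infty$, and it is tuned at infinitely many scales. The theorem is thus compatible with the presence of tails for generic data. We make no claim about solutions which are analytic in $\omega$.
\end{rmkn}

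There are many such solutions. Any burst, once made weak enough, is the last part of one of them.

\begin{thm}\label{thm2}
Let $c_0$ be a smooth symmetric trace-free tensor on $\Sp$, depending on $u$ and compactly supported in $-1<u<0$. Fix $k\geq0$ and $\epsilon>0$. For all sufficiently small $|\eta|$, there is a metric as in Theorem \ref{thm1}, with $M_+=0$, some $M_->0$, and $d\leq1+\epsilon$, whose shear satisfies $c=\eta c_0$ for $u\geq-1$ and $\|c\|_{C^k}\leq\epsilon$.
\end{thm}

If $M_+=0$, we can fill in the center. In the next statement, $r=|x|$ and $u=t-r$.

\begin{thm}\label{thm3}
For every $M>0$, there exist $t_0,d>0$ and a smooth vacuum metric on $[t_0,\infty)\times\R^3$ which is the Minkowski metric for $|x|\leq t$ and is $g_M$ for $|x|\geq t+d$. The slices $t=\mathrm{const}$ are Cauchy hypersurfaces, and all causal geodesics are future complete.
\end{thm}

\subsection{Structure of this paper}
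Section \ref{sec:pre} fixes the notation. In Section \ref{sec:bs}, we write \eqref{eve} as an evolution equation in the reversed time $s=-u$. The unknown is the geometry of an outgoing cone, and the shear acts as a control. We start from $g_{M_+}$, and we must reach $g_{M_-}$ exactly.

The main obstacle is the ingoing part of the field, on which an outgoing wave of high frequency has a negligible linear effect. In Section \ref{sec:three}, we compute the interaction of three nearly parallel outgoing waves. The resulting source is explicit. By varying the angle between the waves, we generate every radial profile except for one Taylor coefficient at infinity. That coefficient can be controlled linearly, apart from the Newman--Penrose constants, which are zero for us.

In Section \ref{sec:train}, we use this to cancel a defect of size $\eps$ with waves of amplitude about $\eps^{1/3}$. Their quadratic effect is much larger than $\eps$. We therefore interlace them with rotated copies of both signs. The cubic effects of the copies cancel, while the total quadratic effect becomes spherically symmetric and only changes the mass. In Section \ref{sec:proof}, we iterate this step on time intervals of finite total length and prove Theorem \ref{thm1}. Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{sec:cor}.

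Several of these ideas have precedents. That high-frequency gravitational waves act as null dust goes back to Choquet-Bruhat \cite{CB}; see also \cite{LR}. Such waves are used to adjust charges in \cite{CR}. Multilinear interactions create waves in new directions in \cite{KLU}, and nonlinearity defeats Holmgren's theorem in \cite{Me}. The use of cubic terms, and the neutralization of even terms by symmetry, come from control theory \cite{Su,Cn}. The final iteration is in the spirit of Nash and Moser.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
We set $s=-u$ and $z=1/r$. The connection of $q$ is $D$, and its Gauss curvature is $\kappa$. We have $\kappa=1$, except in Section \ref{sec:three}, where $\kappa=0$. A \emph{tensor} means a symmetric $q$-trace-free two-tensor. For a one-form $v$, we let $\Dc v$ be the symmetric trace-free part of $Dv$. On tensors, $\Dc\dv=\frac12\Delta-\kappa$. A tensor on $\Sp$ is a sum of electric and magnetic harmonics of degrees $\ell\geq2$, whose divergences are exact and coexact, respectively. In degree $\ell$,
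\begin{equation}\label{eigen}
\Dc\dv=-\tfrac12(\ell-1)(\ell+2).
\end{equation}
The \emph{radial operators} are multiplication by $z$, $\partial_z$, $\int_0^z$, evaluation at $z=0$, and $f\mapsto(f-f|_{z=0})/z$.

The mass $M_+$ is fixed, and all constants may depend on it. A number $z_0\in(0,1)$ will be chosen in Proposition \ref{prop:exist}. For $0\leq s\leq z_0$, we write $\|f(s)\|_k$ for the $C^k$ norm in $(z,\omega)$ on
\[\Sigma_s=[0,2z_0-s]\times\Sp.\]
The norm $\|c\|_{C^k}$ is taken in $(s,\omega)$. We will use the interpolation inequality
\begin{equation}\label{interp}
\|f\|_k\lesssim_j\|f\|_0^{1-k/j}\|f\|_j^{k/j},\qquad 0\leq k\leq j.
\end{equation}

\subsection{Dependence on $\mu$}\label{sec:mu}
The construction involves a large parameter $\mu$ and the scales
\begin{equation}\label{scales}
T=\mu^{-p},\qquad\delta=T^2,\qquad K=T^{-4},\qquad\eps=\mu^{-N},\quad N\geq N_0.
\end{equation}
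They are the length of one step, the length of one pulse, the frequency of a pulse, and the size of the defect. We first take the integer $p$ large, then $N_0$ large depending on $p$, and finally $\mu$ large depending on everything else.

A constant $C$ \emph{in an exponent} never depends on $p$ or $N$, on a varying number of derivatives, or on the order at which a series is truncated. Multiplicative constants may depend on all of these, and on the constants in the hypotheses. They do not depend on $\mu$ or on the particular functions satisfying those hypotheses.

\subsection{A function space}
\begin{defn}
Fix $\vartheta\in[1/2,1)$. For a field $f(s,z,\omega)$ and a number $a>0$, both depending on $\mu$, we write $f=\Oc_\vartheta(a)$, or simply $f=\Oc(a)$, if
\[\|\partial_s^jf\|_k\lesssim_{j,k}a\,\delta^{-j}\mu^{\vartheta k}\qquad\text{for all }j,k\geq0.\]
We call $f$ \emph{negligible} if $f=\Oc(\mu^{-j})$ for every $j$. We set $\vartheta'=(1+\vartheta)/2$.
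\end{defn}

\begin{lem}\label{lem:class}
We have $\Oc(a)\Oc(b)\subset\Oc(ab)$. The operator $D$ and the radial operators map $\Oc(a)$ to $\Oc(\mu a)$. If $f=\Oc_\vartheta(a)$ with $a\leq1$, then the following hold.
\begin{enumerate}[\rm(a)]
\item The part of $f$ of harmonic degree greater than $\mu$ is negligible.
\item If $f$ is real and independent of $s$, then up to a negligible term, $f=\im\sum_\tau f_\tau(\omega)e^{i\tau z}$. The sum is over the integers $0\leq\tau\leq\mu^{\vartheta'}$, and $f_\tau=\Oc(a)$ uniformly in $\tau$.
\end{enumerate}
\end{lem}
\begin{proof}
The first claims follow from Leibniz's rule and Taylor's formula. For (a), each application of $\Delta$ gains $\mu^{2\vartheta-2}$ in $L^2(\Sp)$, and we conclude by Sobolev embedding. For (b), extend $f$ to a $2\pi$-periodic function of $z$ by an extension operator bounded on every $C^k$. Each integration by parts gains $\mu^{\vartheta-\vartheta'}$ in the tail of the Fourier series.
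\end{proof}

\section{A review of the Bondi--Sachs equations}\label{sec:bs}

In Section \ref{sec:system}, we recall the reduction of \eqref{eve} to an evolution system and record its homogeneity. In Section \ref{sec:linear}, we linearize it. In Section \ref{sec:exact}, we solve it for a prescribed small shear and compare the solution with approximate ones.

\subsection{The evolution system}\label{sec:system}
The facts in this paragraph are due to Bondi, van der Burg, Metzner and Sachs. We take the formulas from \cite[Section 3]{MW} and \cite[Section II.A]{FN}. Write $h=(1+\frac12|H|^2)^{1/2}q+H$, where $H$ is a tensor. For a regular vacuum metric, $H$ has no $z^2$ term. Hence there is a smooth tensor $\Psi$ with
\begin{equation}\label{H}
H|_{z=0}=0,\qquad H_z|_{z=0}=c,\qquad H_{zz}=z\Psi.
\end{equation}
Let $\nabla$ be the connection of $h$. The hypersurface equations are
\begin{align}
\partial_r\beta&=\tfrac r{16}|\partial_rh|_h^2,\label{hyp1}\\
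\partial_r(r^4e^{-2\beta}h_{AB}\partial_rU^B)&=2r^4\partial_r(r^{-2}\nabla_A\beta)-r^2\nabla^B\partial_rh_{AB},\label{hyp2}\\
2e^{-2\beta}\partial_rV&=\mathrm{Scal}(h)-2e^{-\beta}\Delta_he^\beta+r^{-2}e^{-2\beta}\nabla_A\partial_r(r^4U^A)-\tfrac12r^4e^{-4\beta}|\partial_rU|_h^2.\label{hyp3}
\end{align}
The evolution equation is the vanishing of the symmetric $h$-trace-free part of
\begin{equation}\label{evol}
r\partial_r(r\partial_uh_{AB})-\tfrac12\partial_r(rV\partial_rh_{AB})+h_{AC}\nabla_B\partial_r(r^2U^C)-2e^\beta\nabla_A\nabla_Be^\beta+Q_{AB}.
\end{equation}
Here $Q$ is a sum of $h$-contractions of $r^4e^{-2\beta}\partial_rU\otimes\partial_rU$, $r^2\partial_rh\otimes\nabla U$ and $r^2U\otimes\nabla\partial_rh$. Under \eqref{H}, these equations integrate without logarithms, and they preserve the form \eqref{H}. The constants of integration are the mass aspect $m$ and the angular momentum aspect $n$:
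\[V=\kappa r-2m+O(z),\quad U=-\tfrac12z^2\dv c+z^3\big(-\tfrac23n+\tfrac1{16}D|c|^2+\tfrac12c\cdot\dv c\big)+O(z^4).\]
The remaining components of \eqref{eve} hold if and only if
\begin{align}
\partial_sm&=\tfrac14\dv\dv\partial_sc+\tfrac18|\partial_sc|^2,\label{meq}\\
\partial_sn_A&=-D_Am-(\Kc c)_A+\tfrac14D_B(\partial_sc^{BC}\,c_{CA})+\tfrac12(D_B\partial_sc^{BC})\,c_{CA},\label{neq}
\end{align}
where $(\Kc c)_A=\frac14D^B(D_Av_B-D_Bv_A)$ with $v=\dv c$. In particular, the Bondi mass $M(s)$, which is the mean of $m(s,\cdot)$, satisfies
\begin{equation}\label{massloss}
M'(s)=\frac1{32\pi}\int_{\Sp}|\partial_sc|^2.
\end{equation}

Once \eqref{H} is imposed, this reduction is local in $\omega$. By scaling it holds for every constant $\kappa>0$. The identities involved are polynomial in $\kappa$, so it also holds for $\kappa=0$. See \cite{BT} for general $q$.

Fix a constant $M\in[0,M_++1]$, and set $X=(m-M,n,\Psi)$. We denote the three components of such a triple by the superscripts $m,n,\Psi$.

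\begin{lem}\label{lem:structure}
The vacuum equations are equivalent to a system
\begin{equation}\label{sys}
\partial_sX=LX+L_0c+\Nc(X,c,\partial_sc).
\end{equation}
Here $L$ is linear, $L_0c$ is linear in $(c,\partial_sc)$, and $\Nc$ vanishes to second order at zero. The system commutes with rotations and has the following properties.
\begin{enumerate}[\rm(a)]
\item For each $k$, $\Nc$ is a smooth map from a neighborhood of zero in $C^{k+C}$ to $C^k$. Its Taylor term of degree $j$ is a finite sum of monomials, formed with products, contractions, and at most $Cj$ operators which are radial or equal to $D$.
\item Give weight $0$ to $c,\Psi$ and the radial operators, weight $1$ to $n,D$, and weight $2$ to $m,M,\kappa,\partial_s$. Then every monomial in the equations for $m,n,\Psi$ has weight $4,3,2$, respectively.
\end{enumerate}
\end{lem}
\begin{proof}
We solve \eqref{H}--\eqref{hyp3} for $H,\beta,U,V$ by successive integrations in $z$. These fields have weights $0,0,1,2$. The trace-free part of $\partial_r$ is a metric connection on the rank two bundle of $h$-trace-free symmetric two-tensors. So \eqref{evol} is solved for $r\partial_uh$ by one more integration, with an integrating factor which is a rotation by an angle of weight $0$. The result has weight $2$, and it determines $\partial_s\Psi$.

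Since the solutions are smooth at $z=0$, all divisions by $z$ can be written with radial operators. Thus the right side of \eqref{sys} is a finite composition of products, contractions, $D$, radial operators, and analytic functions of quantities of weight $0$. Together with \eqref{meq} and \eqref{neq}, this gives (a) and (b).
\end{proof}

\subsection{The linearized system}\label{sec:linear}
Set $W=\kappa-2Mz$. The linearizations of \eqref{hyp2} and \eqref{evol} are
\[U_{zz}-2z^{-1}U_z=\dv H_z,\qquad\partial_s(H_z-H/z)=\tfrac12z^2(WH_z)_z+\Dc(U_z-2U/z).\]
The first equation gives $\partial_z^2(U_z/z)=\dv\Psi$, and we have $\partial_z(U_z/z)=-2n$ at $z=0$. Apply $z^{-2}\partial_zz$ to the second equation, so that its last term becomes $\Dc\partial_z(U_z/z)$; compare \cite{Bi}. We obtain
\begin{equation}\label{L}
\begin{aligned}
(LX)^m&=0,\qquad(LX)^n=-Dm,\\
(LX)^\Psi&=-2\Dc n+\int_0^z(\Dc\dv-3Mz')\Psi\,dz'+\tfrac12z^2W\Psi_z+(2\kappa z-6Mz^2)\Psi,\\
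L_0c&=(\tfrac14\dv\dv\partial_sc,\ -\Kc c,\ -3Mc).
\end{aligned}
\end{equation}
We will take $z_0$ so small that $|z^2W|\leq1/10$ for $z\leq2z_0$.

\begin{lem}\label{lem:linear}
There is an integer $k_0$ such that, for every smooth $X$ and $0\leq s_0\leq s_1\leq z_0$,
\[\|X(s_1)\|_0\lesssim\|X(s_0)\|_{k_0}+\sup_{s_0\leq s\leq s_1}\|(\partial_s-L)X(s)\|_{k_0}.\]
\end{lem}
\begin{proof}
Let $G=(\partial_s-L)X$. By \eqref{L}, integration in $s$ controls $X^m$, then $n$, and then $\Psi$ and $\Psi_s$ at $z=0$, with any fixed number of angular derivatives. Differentiating the last equation in $z$ gives the wave equation
\[2\Psi_{sz}-w\Psi_{zz}-\Delta\Psi=b_1(z)\Psi_z+b_0(z)\Psi+2\partial_zG^\Psi,\qquad w=z^2W,\]
with polynomials $b_0,b_1$. The multiplier $\Psi_s+\Psi_z$, with a zeroth order term added, produces the current
\begin{align*}
J^s&=(1+\tfrac w2)|\Psi_z|^2+\tfrac12|D\Psi|^2+|\Psi|^2,\\
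J^z&=|\Psi_s|^2-w\Psi_s\cdot\Psi_z-\tfrac w2|\Psi_z|^2+\tfrac12|D\Psi|^2+|\Psi|^2.
\end{align*}
The sum $J^s+J^z$ controls $\Psi$ and all its first derivatives. Integrate over $s_0\leq s\leq s_1$, $0\leq z\leq2z_0-s$, with the weight $e^{-C(s+z)}$. The weight absorbs the bulk terms, the flux through $s+z=2z_0$ has a good sign, and the flux through $z=0$ is already controlled. This bounds $\Psi$ and $\Psi_z$ in $L^2(\Sigma_{s_1})$. We finish by commuting with $\Delta$ and using Sobolev embedding.
\end{proof}

\subsection{Solutions with prescribed shear}\label{sec:exact}
\begin{prop}\label{prop:exist}
There exist $z_0,\epsilon_0>0$ and positive integers $k_1,\nu$ with the following property. Each smooth tensor $c$ which vanishes for $s\leq0$ and has $\|c\|_{C^{k_1}}\leq\epsilon_0$ determines a regular vacuum metric on $\{s\leq z_0,\ z\leq2z_0\}$ with shear $c$. This metric equals $g_{M_+}$ for $s\leq0$, and $M(s)\leq M_++1$. Moreover:
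\begin{enumerate}[\rm(a)]
\item Its restriction to $s\leq s_0$ depends only on $c|_{s\leq s_0}$.
\item We have $(m,n,\Psi)\to(M_+,0,0)$ uniformly as $\|c\|_{C^{k_1}}\to0$.
\item If $\lambda\geq1$ and $\|c\|_{C^k}\lesssim_k\lambda^k$ for all $k$, then $\|(m,n,\Psi)(s)\|_k\lesssim_k\lambda^{\nu k}$ for all $k$.
\end{enumerate}
\end{prop}
\begin{proof}
After time reversal, this is the asymptotic characteristic initial value problem of Friedrich \cite{Fr} and K\'ann\'ar \cite{Ka}. We use the version in \cite[Lemmas 3--5, Proposition 2, Theorem 1]{HVZ}, which says the following. There are double null coordinates $(s,\rho,\omega)$ in which null infinity is $\{\rho=0\}$ and $\omega$ is constant on the generators of $\{s=\mathrm{const}\}$. In them, the conformal vacuum equations reduce to a symmetric hyperbolic system
\begin{equation}\label{shs}
A^\alpha(\mathbf w)\partial_\alpha\mathbf w=B(\mathbf w).
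\end{equation}
The unknown includes the conformal factor $\Omega$ and a null frame of $\Omega^2g$. The matrices $A^s,A^\rho$ are diagonal, nonnegative and of constant rank, and their sum is positive definite. The value of $\mathbf w$ on $\rho=0$ is computed from the shear by finitely many differentiations, algebraic operations and ODEs along the generators. With these data, and Schwarzschild data on $s=0$, the system has a unique smooth solution near $s=\rho=0$, and this solution gives a vacuum metric. We fix the gauge so that $(s,\omega)$ are Bondi coordinates on $\rho=0$. Uniqueness in domains of dependence gives (a). It remains to make the construction quantitative.

First consider the derivatives on $\rho=0$. For the components outside $\ker A^\rho$, equation \eqref{shs} expresses $\partial_\rho^j\mathbf w$ through lower $\rho$-derivatives and one tangential derivative. For the other components, $\partial_\rho^j\mathbf w$ solves a linear ODE in $s$ with bounded coefficients, whose source contains one more tangential derivative. Thus each $\partial_\rho$ costs at most two tangential derivatives. Under the hypothesis of (c), induction gives
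\begin{equation}\label{jets}
|\partial^k\mathbf w|\lesssim_k\lambda^{Ck}\qquad\text{on }\rho=0.
\end{equation}
In the same way, if $k_1$ is large, the derivatives of order at most $20$ on $\rho=0$ converge to those of the Schwarzschild solution $\mathbf w_0$ as $\|c\|_{C^{k_1}}\to0$.

The solution of \eqref{shs} is obtained by Rendall's method \cite{Re}. One extends the Taylor series on $\rho=0$ to an approximate solution, and solves an ordinary Cauchy problem for the correction. The extension can be taken equal to $\mathbf w_0$ for $s\leq0$ and close to it in $C^{20}$. By Cauchy stability, $\mathbf w$ exists on a fixed region $\{0\leq\rho\leq\rho_0,\ 0\leq s+\rho\leq\rho_0\}$. There it tends to $\mathbf w_0$ in $C^6$ as $\|c\|_{C^{k_1}}\to0$.

Now apply the $H^k$ energy estimate on the slices $s+\rho=\mathrm{const}$ of this region. The frame is local on $\Sp$, so we use two overlapping patches and finite speed of propagation, decreasing $\rho_0$ if necessary. As $\mathbf w$ is bounded in $C^1$, Moser's inequalities make the estimate linear in the $H^k$ norm. The first slice and the side $\rho=\rho_0$ lie in $s\leq0$, and the flux through $\rho=0$ is bounded by \eqref{jets}. Hence $\|\mathbf w\|_{C^k}\lesssim_k\lambda^{Ck}$.

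Finally, let $\widehat h$ be the metric induced by $\Omega^2g$ on the spheres. Then $z=\Omega(\det q/\det\widehat h)^{1/4}$ and $h=(\det q/\det\widehat h)^{1/2}\widehat h$ are smooth functions of $\mathbf w$ and $\omega$, and $\partial_\rho z\gtrsim1$. Replacing $\rho$ by $z$ gives the form \eqref{bs} and preserves bounds of the type $\lambda^{Ck}$. Parts (b) and (c) follow from \eqref{H}, \eqref{meq} and \eqref{neq}.
\end{proof}

\begin{lem}\label{lem:np}
For these solutions, if $c(s,\cdot)=0$, then $\Psi_z(s,0,\cdot)$ has no component of degree $2$.
\end{lem}
\begin{proof}
On this cone, $H=O(z^3)$ and $\beta=O(z^6)$. Thus $r$ is an affine parameter up to $O(r^{-5})$. In an orthonormal frame of the spheres, the curvature component $\mathrm{Riem}(\partial_r,\cdot,\partial_r,\cdot)$ equals
\[-\tfrac12r^{-1}\partial_r^2(rH)+O(z^8)=-\tfrac12z^5\Psi+O(z^8).\]
By the theorem of Newman and Penrose \cite{NP}, the degree $2$ part of the $r^{-6}$ coefficient of this component, expanded in an affine parameter, is independent of $u$. It vanishes for $s\leq0$.
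\end{proof}

The loss of derivatives in Lemma \ref{lem:linear} is harmless for very accurate approximations.

\begin{lem}\label{lem:stab}
There is an integer $k_2$ with the following property. Let $j>5k_2$. Suppose that $X$ solves \eqref{sys} on $[s_0,s_1]$, that $\wt X$ solves it up to an error $O(\lambda^{-j})$ in $\|\cdot\|_{k_2}$, and that $\wt X(s_0)=X(s_0)$. Suppose also that
\[\|(\wt X,c,\partial_sc)\|_{k_2}\leq\lambda^{-3k_2},\qquad\|X\|_k+\|\wt X\|_k\lesssim_k\lambda^k\quad\text{for all }k.\]
If $\lambda$ is large, then $\|X-\wt X\|_0\lesssim\lambda^{-j}$ on $[s_0,s_1]$.
\end{lem}
\begin{proof}
Choose $k_2\geq k_0$ so that $\Nc$ maps $C^{k_2}$ smoothly to $C^{k_0}$ near zero, and set $Y=X-\wt X$. By interpolation, with $k$ large,
\[\|Y\|_{k_2}\lesssim\lambda^{2k_2}\|Y\|_0+\lambda^{2k_2-2k}\|Y\|_k\lesssim\lambda^{2k_2}\|Y\|_0+\lambda^{-j}.\]
As long as $\|Y\|_0\leq\lambda^{-5k_2}$, we thus have $\|X\|_{k_2}\lesssim\lambda^{-3k_2}$. Since $\Nc$ vanishes to second order, Lemma \ref{lem:linear} yields
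\[\sup\|Y\|_0\lesssim\lambda^{-3k_2}\sup\|Y\|_{k_2}+\lambda^{-j}\lesssim\lambda^{-k_2}\sup\|Y\|_0+\lambda^{-j}.\]
A continuity argument in $s$ concludes the proof.
\end{proof}

\section{An interaction of three waves}\label{sec:three}

In this section we take $\kappa=M=0$ and $q=dx^2+dy^2$. This planar system is the high-frequency limit of \eqref{sys}. We set $\ep=dx^2-dy^2$ and $\ex=2\,dx\,dy$.

On a function of $z$ multiplied by $e^{i(\alpha s+\xi x)}$, the operator $\partial_s-L$ acts as
\[P_{\alpha,\xi}(m,n,\Psi)=\Big(i\alpha m,\ i\alpha n+i\xi m\,dx,\ i\alpha\Psi+\tfrac12\xi^2\int_0^z\Psi+2i\xi\,dx\,\widehat\otimes\,n\Big),\]
where $\widehat\otimes$ is the symmetric trace-free product. For $\alpha\neq0$, this triangular operator is invertible. Indeed, the solution to $i\alpha\Psi+\frac12\xi^2\int_0^z\Psi=G$ is
\begin{equation}\label{volterra}
\Psi=\frac1{i\alpha}\Big(G+\frac{i\xi^2}{2\alpha}\int_0^ze^{i\xi^2(z-z')/2\alpha}G(z')\,dz'\Big).
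\end{equation}

Fix $\alpha_1,\alpha_2>0$ and $b\in\R$. Let $\varphi_1=\alpha_1s+bx$, $\varphi_2=\alpha_2s-bx$, $\varphi_3=-\varphi_1-\varphi_2$, and
\[c=(a_1e^{i\varphi_1}+a_2e^{i\varphi_2})\,\ex+a_3e^{i\varphi_3}\,\ep.\]
The $a_j$ are formal variables, and we compute modulo $a_1^2,a_2^2,a_3^2$. By inverting $P_{\alpha,\xi}$, we solve \eqref{sys} uniquely at the orders $a_j$ and $a_ja_k$, with functions of $z$ multiplied by $e^{i\varphi_j}$ and $e^{i(\varphi_j+\varphi_k)}$. The coefficient of $a_1a_2a_3$ in $\Nc$ is then a function $G(z)$.

\begin{prop}\label{prop:three}
We have $G=(0,0,-i\Lambda\,\Mc(e^{i\tau z})\,\ep)$, where
\[\tau=\frac{b^2}2\Big(\frac1{\alpha_1}+\frac1{\alpha_2}\Big),\qquad\Lambda=\alpha_1+\alpha_2-\frac{\alpha_1\alpha_2}{2(\alpha_1+\alpha_2)}>0,\]
and
\[\Mc f=(3+z\partial_z)\big(f-z\partial_zf-2f|_{z=0}\big).\]
\end{prop}

\begin{rmk}\label{rmk:inverse}
The range of $\Mc$ consists exactly of the smooth $\Psi$ with $\Psi_z(0)=0$. This is consistent with Lemma \ref{lem:np}. For such a $\Psi$, a solution to $\Mc f=\Psi$ is
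\[f(z)=-F(0)-z\int_0^z\frac{F(z')-F(0)}{z'^2}\,dz',\qquad F(z)=\int_0^1t^2\Psi(tz)\,dt.\]
In particular, if $\Psi=\Oc(a)$, then $f=\Oc(\mu^2a)$.
\end{rmk}

We prove the proposition by a Kaluza--Klein reduction in $y$; see \cite{Ge}.

\subsection{Reduction to scalar equations}
By \eqref{meq} and \eqref{neq}, $G^m=G^n=0$. Since $L$ annihilates functions of $z$ alone, adding the term $a_1a_2a_3\,sG$ gives a solution to \eqref{sys} modulo the squares. So we have a formal vacuum metric which is independent of $y$. With $h=e^{2\gamma}dx^2+e^{-2\gamma}(dy+w\,dx)^2$, it reads
\[g=g_3+f^2(dy+\mathcal A)^2,\qquad g_3=-\frac Vre^{2\beta}du^2-2e^{2\beta}du\,dr+r^2e^{2\gamma}(dx-U^xdu)^2,\]
where $f=re^{-\gamma}$ and $\mathcal A=w\,dx+O(z^2)\,du$. For a field $\gamma$, say, we write $\gamma_{12}$ for its coefficient of $a_1a_2$, and so on.

The metric is invariant under $(y,a_1,a_2)\mapsto-(y,a_1,a_2)$. Hence $\mathcal A$ has only the coefficients $1,2,13,23$. The fields $\gamma,\beta,V,U^x$ have only the coefficients $3,12,123$, so they are independent of $x$. By \eqref{L}, the third wave alone has $X_3=0$, and $\beta_3=V_3=U^x_3=0$. It follows that any product of two of $\beta,V,U^x$, or of one of them with $\mathcal A$, vanishes.

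We replace $a_3$ by $2a_3$, so that $\gamma_3=ze^{i\varphi_3}$ and the added term is $2a_1a_2a_3\,sG$. Now $H_{xx}=\sinh2\gamma+\frac12e^{-2\gamma}w^2$. The nonlinear terms here contribute a function independent of $s$ to the coefficient $123$. Therefore
\begin{equation}\label{Ggamma}
G^\Psi=z^{-1}\partial_z^2\partial_s\gamma_{123}\ \ep.
\end{equation}

Let $F=d\mathcal A$ and $g'=g_3+f^2dy^2$. With indices referring to $g_3$, the vacuum equations are
\[\nabla^a(f^3F_{ab})=0,\qquad\Ric(g')_{ab}=\tfrac12f^2F_{ac}F_b{}^c,\qquad f^{-2}\Ric(g')_{yy}=-\tfrac14f^2F_{ab}F^{ab}.\]
The first one gives a twist potential $\psi$ with $F=\pm f^{-3}*d\psi$, whose coefficients have the same phases as those of $\mathcal A$. Set $\Theta=\frac12f^{-4}d\psi\otimes d\psi$. Then
\begin{equation}\label{kk}
\nabla^a(f^{-3}\nabla_a\psi)=0,\qquad\Ric(g')=\Theta-(\operatorname{tr}\Theta)\,g_3+(\operatorname{tr}\Theta)f^2dy^2.
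\end{equation}
Put $\varrho=ze^{2\gamma}$ and $\phi=\varrho\psi$. With a suitable choice of sign, $F_{ux}=\varrho^2\psi_u=\varrho(\phi_u-2\gamma_u\phi)$. Since $F_{ux}=z\partial_uc_{xy}+O(z^2)$, the function $\phi$ is smooth and $\phi|_{z=0}=c_{xy}$. The first equation in \eqref{kk} becomes
\begin{equation}\label{phieq}
2\phi_{uz}+e^{-2\gamma}\phi_{xx}=2\varrho^{-1}\varrho_{uz}\,\phi.
\end{equation}

The Ricci curvatures of $g'$ in the unit $x$ and $y$ directions are
\[r^{-2}e^{-2\beta}\big(-V_r\pm[2r(r\gamma)_{ur}-(rV\gamma_r)_r]\big).\]
The value of $\Theta$ in the unit $x$ direction is $\frac12z^4e^{-2\gamma}\phi_x^2$, and
\[\operatorname{tr}\Theta=\tfrac12z^4e^{-2\gamma}\phi_x^2+z^4\varrho^2\psi_u\psi_z.\]
Taking the sum and the difference of these two components of \eqref{kk}, we obtain
\begin{align}
V_z&=\tfrac14e^{-2\gamma}\phi_x^2,\label{Veq}\\
-4z^{-1}(\gamma/z)_{uz}&=2(zV\gamma_z)_z-\tfrac12e^{-2\gamma}\phi_x^2+2(\phi_u-2\gamma_u\phi)(\phi/z-\phi_z+2\gamma_z\phi).\label{gammaeq}
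\end{align}

\subsection{Computing the cubic coefficient}
We introduce the abbreviations
\[\sigma_j=-i\alpha_j,\quad\sigma=\sigma_1+\sigma_2,\quad\sigma_*=\sigma_1\sigma_2/\sigma,\quad B=b^2/2,\quad t=B/\sigma_*=i\tau,\quad E=e^{tz}.\]
Then $\gamma_3=ze^{-\sigma u}$. At first order, \eqref{phieq} gives
\[\phi_1=e^{\sigma_1u+ibx+Bz/\sigma_1},\qquad\phi_2=e^{\sigma_2u-ibx+Bz/\sigma_2}.\]
By \eqref{meq}, $V_{12}=\sigma_*e^{\sigma u}$ at $z=0$. So \eqref{Veq} yields $V_{12}=\sigma_*e^{\sigma u}E$. The coefficient $13$ of \eqref{phieq} is
\[\sigma_2\partial_z\phi_{13}+B\phi_{13}=(4\sigma+2Bz)e^{-\sigma u}\phi_1,\qquad\phi_{13}|_{z=0}=0.\]
The same holds with $1$ and $2$ exchanged. Hence $\sigma_2\phi_{13}\phi_2=\sigma_1\phi_{23}\phi_1=Q(z)$, where
\[Q'=(4\sigma+2Bz)E,\qquad tQ=(4\sigma-2\sigma_*+2Bz)E-(4\sigma-2\sigma_*).\]
The terms on the right side of \eqref{gammaeq} have the following coefficients $123$:
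\[\begin{array}{lcl}
2(zV\gamma_z)_z&:&2(\sigma_*+Bz)E,\\[2pt]
-\frac12e^{-2\gamma}\phi_x^2&:&4BzE-2tQ,\\[2pt]
2\phi_u(\phi/z-\phi_z)&:&4tQ-4Q',\\[2pt]
4\gamma_z\phi\phi_u&:&4\sigma E,\\[2pt]
-4\gamma_u\phi(\phi/z-\phi_z)&:&4\sigma(2-tz)E.
\end{array}\]
Their sum is $(4\sigma-2\sigma_*)\big((1-tz)E-2\big)$. Since $\sigma-\sigma_*/2=-i\Lambda$, we have
\[\partial_s\partial_z(\gamma_{123}/z)=-i\Lambda z\big((1-tz)E-2\big).\]
Insert this into \eqref{Ggamma}, using $z^{-1}\partial_z^2\gamma=z^{-2}\partial_z(z^2\partial_z(\gamma/z))$. This proves Proposition \ref{prop:three}.

\section{Trains of high-frequency pulses}\label{sec:train}

We return to $\kappa=1$ and carry out one step of the construction for approximate solutions. We translate $s$ so that the step occupies $[0,T]$, and we keep the $z$-interval of the initial cone throughout. Recall the scales \eqref{scales}.

\begin{prop}\label{prop:train}
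Let $X_0=\Oc_\vartheta(\eps)$, and suppose that $\partial_zX_0^\Psi|_{z=0}$ has no component of degree $2$. There are tensors $c^a$, $0\leq a\leq\eps^{3/10}$, affine in $a$ and supported in $T/8\leq s\leq7T/8$, with the following properties.
\begin{enumerate}[\rm(a)]
\item We have $\|c^a\|_{C^k}\lesssim_k\eps^{3/10}K^k$. The quantity $\frac1{32\pi}\iint|\partial_sc^a|^2$ is less than $\frac14\eps^{3/5}$ for $a=0$ and greater than $2\eps^{3/5}$ for $a=\eps^{3/10}$.
\item For every $j$, there is an $\wt X$ on $[0,T]$ which solves \eqref{sys} with shear $c^a$ up to an error $O(\mu^{-j})$ in $\|\cdot\|_{k_2}$, and such that
\[\wt X(0)=X_0,\qquad\|\wt X\|_k\lesssim_k\eps^{1/4}K^k,\qquad\wt X(T)=(\mathrm{const},0,0)+\Oc_{\vartheta'}(\eps\mu^{-2}).\]
\end{enumerate}
\end{prop}

In Sections \ref{sec:pulse} and \ref{sec:mean}, we study a single pulse. In Section \ref{sec:sum}, we add up the effects of many pulses. We choose them in Section \ref{sec:choice}. Throughout, $\Oc$ means $\Oc_{\vartheta'}$ unless we indicate otherwise.

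\subsection{Pulses}\label{sec:pulse}
Fix $\chi\in C_c^\infty((\frac14,\frac34))$ with $\chi\geq0$ and $\int\chi=1$, and set $\chi_i=\int\chi^i$. Also fix finitely many pairs $(\zeta_l,\theta_l)$ on $\Sp$. Here the $\zeta_l\geq0$ are smooth with $\sum\zeta_l^2=1$, and each $\theta_l$ is the distance from a point and is smooth near $\operatorname{supp}\zeta_l$. By compactness, we can arrange that at every point there are two indices with $\zeta_l>0$ for which the $d\theta_l$ are neither parallel nor perpendicular.

Define $\ep^l,\ex^l$ as in Section \ref{sec:three}, with $(dx,dy)$ replaced by $(d\theta_l,*d\theta_l)$. At each point, the forms $\zeta_ld\theta_l$ span the one-forms and the $\zeta_l\ep^l$ span the tensors. So every one-form $v$ and every tensor $F$ can be written as
\begin{equation}\label{frames}
v=\sum_l\zeta_l^2v_l\,d\theta_l,\qquad F=\sum_l\zeta_l^3F_l\,\ep^l,
\end{equation}
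where $v\mapsto v_l$ and $F\mapsto F_l$ are fixed smooth bundle maps.

\begin{defn}
Let $(\zeta,\theta)$ be one of the pairs above, or a rotation of one. Let $b^2\lesssim\mu^{\vartheta'}$, and set
\[\varphi_1=Ks+\sqrt K\,b\theta,\qquad\varphi_2=\sqrt2Ks-\sqrt K\,b\theta,\qquad\varphi_3=-\varphi_1-\varphi_2.\]
A \emph{pulse of size $a$} is a tensor
\[c=\chi(s/\delta)\sum_{j=1}^3A_j(\omega)e^{i\varphi_j}+\text{complex conjugate},\]
where the $A_j=\Oc(a)$ are complex tensors supported in $\operatorname{supp}\zeta$.
\end{defn}

For $\alpha=j_1+\sqrt2j_2$ with $j_1,j_2\in\mathbb Z$, we put
\[\varphi^\alpha=j_1\varphi_1+j_2\varphi_2=K\alpha s+\sqrt K\xi\theta,\qquad\xi=(j_1-j_2)b.\]
Since $\sqrt2$ is irrational, $\alpha$ determines $\xi$, and $\alpha=0$ only if $j_1=j_2=0$. We work with finite sums $\sum G_\alpha e^{i\varphi^\alpha}$. We call $G_0$ the \emph{mean} and the rest the \emph{oscillating part}. The coefficients of the oscillating part will be supported in $\operatorname{supp}\chi(\cdot/\delta)\times\operatorname{supp}\zeta$. Fix a truncation order $J\geq3$. We invert $\partial_s-L$ approximately on each part.

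\emph{The oscillating part.} Rescale triples by $(m,n,\Psi)\mapsto(K^{-1}m,K^{-1/2}n,\Psi)$. In the rescaled variables, \eqref{L} gives
\[K^{-1}e^{-i\varphi^\alpha}(\partial_s-L)e^{i\varphi^\alpha}=P_{\alpha,\xi}+R_\alpha,\]
where $d\theta$ takes the place of $dx$. Each term of $R_\alpha$ contains $\kappa$, or $M$, or a derivative which does not fall on the exponential. As $K^{-1/2}=(K\delta)^{-1}=T^2$, the operator $R_\alpha$ maps $\Oc(a)$ to $\Oc(\mu^CTa)$. The exponential in \eqref{volterra} has modulus one and frequency $O_\alpha(\mu^{\vartheta'})$. Hence $P_{\alpha,\xi}^{-1}$ maps $\Oc(a)$ to $\Oc(\mu^Ca)$, with $C$ independent of $\alpha$. We use the approximate inverse
\begin{equation}\label{osc}
K^{-1}\sum_{j=0}^J(-P_{\alpha,\xi}^{-1}R_\alpha)^jP_{\alpha,\xi}^{-1}.
\end{equation}
It preserves supports in $(s,\omega)$.

\emph{The mean.} For a source $G_0$ and an initial value $Y$, we use
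\begin{equation}\label{mean}
E(s)Y+\int_0^sE(s-s')G_0(s')\,ds',\qquad E(s)=\sum_{j=0}^J\frac{(sL)^j}{j!}.
\end{equation}
For $|s|\leq T$, the operator $E(s)-1$ gains a factor $\mu^CT$.

In the original variables, both \eqref{osc} and \eqref{mean} lose at most a factor $K^C$. Their errors are smaller than their inputs by a factor $K^C(\mu^CT)^J$.

\subsection{The mean sources of a pulse}\label{sec:mean}
Let $c$ be a pulse, and let $X_1$ be obtained from $L_0c$ by \eqref{osc}. Denote by $G_2[c]$ the mean of the quadratic terms of $\Nc(X_1,c,\partial_sc)$. Let $X_2$ be obtained from their oscillating part by \eqref{osc}. Denote by $G_3[c]$ the mean of the terms of $\Nc(X_1+X_2,c,\partial_sc)$ which are cubic in $c$. The maps $G_2,G_3$ are homogeneous of degrees $2,3$ and commute with rotations. They depend on $J$, but the next two lemmas hold for every $J$.

\begin{lem}\label{lem:values}
Let $f(\omega)=\Oc(a)$ be supported in $\operatorname{supp}\zeta$, and write $\chi=\chi(s/\delta)$.
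\begin{enumerate}[\rm(a)]
\item Let $f$ be real, and let $c(f,b)$ be the pulse with $A_1=f\ep$ and $A_2=A_3=0$. Then $G_3[c(f,b)]=0$, and
\begin{align*}
K^{-2}G_2[c(f,0)]&=\tfrac12\chi^2\,(f^2,0,0)+\Oc(a^2\mu^CT),\\
K^{-3/2}\big(G_2[c(f,\pm1)]-G_2[c(f,0)]\big)&=\mp\chi^2\,(0,f^2d\theta,0)+\Oc(a^2\mu^CT).
\end{align*}
\item Let $c$ be the pulse with $A_1=A_2=a\zeta\ex$ and $A_3=f\ep$. Take $\tau,\Lambda$ from Proposition \ref{prop:three} with $(\alpha_1,\alpha_2)=(1,\sqrt2)$. Then
\[K^{-1}G_3[c]=2\Lambda\chi^3a^2\zeta^2\,\big(0,0,\Mc\im(fe^{i\tau z})\,\ep\big)+\Oc(a^3\mu^CT).\]
\end{enumerate}
\end{lem}
\begin{proof}
We rescale as above and divide the equations by $K$. By Lemma \ref{lem:structure}(b), all powers of $K$ then cancel in a monomial without $\kappa$ and $M$ in which every $D$ and $\partial_s$ falls on an exponential. These terms form the planar system at the point $\omega$, with frozen amplitudes. Every other term gains a factor $\mu^CT$. The same is true of \eqref{osc}. So the rescaled $X_1,X_2,G_2,G_3$ equal their planar counterparts, up to errors which gain $\mu^CT$ over the appropriate power of $a$.

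Three of the phases $\pm\varphi_j$ add up to zero only if they are $\pm(\varphi_1,\varphi_2,\varphi_3)$. Thus (b) follows from Proposition \ref{prop:three}, and $G_3=0$ in (a).

In (a), the same count gives $G_2^\Psi=\Oc(K\mu^Ca^2)$. We read the other components from \eqref{meq} and \eqref{neq}. Here $c=F\ep$ with $F=2\chi f\cos\varphi_1$. The mean of $\frac18|\partial_sc|^2$ is
\[\tfrac12f^2\big(K^2\chi^2+\delta^{-2}(\chi')^2\big),\]
which does not depend on $b$. The first quadratic term in \eqref{neq} is a divergence, so its mean is $\Oc(K\mu^Ca^2)$. Up to such an error, the second has the mean of $\frac12F\,D\partial_sF$, which is $-K^{3/2}b\chi^2f^2d\theta$.
\end{proof}

We write $G\equiv G'$ if $G-G'$ is the sum of a negligible term and a term $(g(s),0,0)$. Note that $L$ annihilates terms of the latter kind.

\begin{lem}\label{lem:comp}
Let $c$ be a pulse of size $a\leq\eps^{3/10}$. There is a list of $O(\mu^3)$ pulses $c'$ of size $a$, linear in $c$, such that
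\[\sum G_2[c']\equiv-G_2[c],\qquad\sum G_3[c']=0.\]
We call this list the \emph{complement} of $c$.
\end{lem}
\begin{proof}
The matrix coefficients of $SO(3)$ of degree at most $\mu$ span a translation invariant space of dimension $O(\mu^3)$. By Carath\'eodory's theorem, the Haar mean on this space is a convex combination $\sum w_i\delta_{\mathcal R_i}$ of $O(\mu^3)$ point masses. After a translation, we may assume that $w_0$ is the largest weight and that $\mathcal R_0$ is the identity. Take the pulses
\[\pm(w_i/2w_0)^{1/2}\,\mathcal R_ic,\qquad i\neq0.\]
Their cubic means cancel in pairs, and
\[G_2[c]+\sum G_2[c']=w_0^{-1}\sum_iw_i\mathcal R_iG_2[c].\]
By Lemma \ref{lem:class}(a), the right side is rotation invariant up to a negligible term. An invariant function on $\Sp$ is constant, while invariant one-forms and tensors vanish.
\end{proof}

\subsection{The effect of a train}\label{sec:sum}
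Set $I=\lceil\mu^5\rceil$. Let $c_1,\dots,c_I$ be pulses of size $\eps^{3/10}$, with uniform constants, and extend the list by $c_{j+I}=c_j$. Let $A(\omega)=\Oc(\eps\mu^C)$ be a tensor. We consider the shear
\begin{equation}\label{train}
c=T^{-3}\chi''(s/T)\,A+\sum_{j\in\mathbb Z}\chi(j\delta/T)\,c_j(s-j\delta).
\end{equation}
The pulses in this sum have disjoint supports. We also define
\begin{equation}\label{Z}
Z(A)=-L^2\big(0,\ \tfrac14D\dv\dv A+\Kc A,\ 3MA\big).
\end{equation}

\begin{lem}\label{lem:sum}
Suppose that there are $Y_2,Y_3=\Oc(\eps\mu^C)$, independent of $s$, such that for every $J$,
\begin{equation}\label{target}
\frac TI\sum_{j=1}^IG_i[c_j]\equiv\chi_i^{-2}\chi(s/\delta)^i\,Y_i+\Oc(\eps\mu^CT),\qquad i=2,3.
\end{equation}
Then the conclusion of Proposition \ref{prop:train}(b) holds for the shear \eqref{train}, with the final value replaced by
\[\wt X(T)=X_0+Z(A)+Y_2+Y_3+(\mathrm{const},0,0)+\Oc(\eps\mu^CT).\]
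\end{lem}
\begin{proof}
Assign degree $1$ to the pulses, and degree $3$ to $X_0$ and $A$. We solve \eqref{sys} degree by degree and set $\wt X=X_1+\dots+X_J$. The source of $X_i$ is a mean on $[0,T]$ plus an oscillating part on each pulse. We apply \eqref{mean} to the former, with initial value $X_0$ if $i=3$ and zero otherwise. We apply \eqref{osc} to the latter.

By Lemma \ref{lem:structure}(a), each term of $X_i$ contains at most $Ci$ operators, and each operator loses at most $K^C$. So the coefficients of $X_i$ are $\Oc((\eps^{3/10}K^C)^i)$. For large $N_0$, this gives $\|\wt X\|_k\lesssim\eps^{1/4}K^k$. By Taylor's formula, the error in \eqref{sys} is at most a constant times
\[K^C(\mu^CT)^J+(\eps^{3/10}K^C)^{J+1}\]
in $\|\cdot\|_{k_2}$. This is $O(\mu^{-j})$ if $J$ is large.

At $s=T$, only the means survive. The term $X_1$ has no mean. The terms with $i\geq4$ contribute $\Oc(\eps^{6/5}K^C)\subset\Oc(\eps T)$. The initial value contributes $X_0+\Oc(\eps\mu^CT)$. For the first term of \eqref{train}, we insert \eqref{L} into \eqref{mean} and integrate by parts until no derivative remains on $\chi$. Up to $\Oc(\eps\mu^CT)$, the result is
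\[L^3(\tfrac14\dv\dv A,0,0)-L^2(0,\Kc A,3MA)=Z(A).\]

It remains to treat the nonlinear sources of degrees $i=2,3$. The interaction of $X_1$ with the mean of $X_2$ has no mean. So on the $j$th pulse the mean source is $\chi(j\delta/T)^iG_i[c_j](s-j\delta)$, and the total contribution is
\[\sum_j\chi(j\delta/T)^i\int_0^\delta E(T-j\delta-s)\,G_i[c_j](s)\,ds.\]
Fix the residue of $j$ modulo $I$. Recall that $E$ is a polynomial. We are thus sampling, with spacing $I\delta$, compactly supported functions which are smooth at the scale $T$. As $I\delta/T\leq\mu^{-1}$, Poisson's summation formula replaces the sum by an integral with a negligible error. Adding the residues, we get
\[\frac1{I\delta}\int\chi(t/T)^i\int_0^\delta E(T-t-s)\sum_{j=1}^IG_i[c_j](s)\,ds\,dt.\]
Now we use \eqref{target}. The operator $E$ fixes the terms $(g(s),0,0)$, and it changes the others by a relative error $\mu^CT$. The integral is therefore $Y_i+(\mathrm{const},0,0)+\Oc(\eps\mu^CT)$.
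\end{proof}

\subsection{Proof of Proposition \ref{prop:train}}\label{sec:choice}
We first choose $A$. By \eqref{L} and \eqref{Z}, we have $Z(A)^m=Z(A)^n=0$ and
\[\partial_zZ(A)^\Psi|_{z=0}=2(\Dc\dv+2)\,\Dc\big(\tfrac14D\dv\dv A+\Kc A\big).\]
If $A$ is an electric or a magnetic harmonic of degree $\ell$, then the last bracket equals $\mp\frac14\ell(\ell+1)\dv A$. By \eqref{eigen}, the right side is then
\[\mp\tfrac18(\ell-2)(\ell-1)\ell(\ell+1)(\ell+2)(\ell+3)\,A.\]
This operator has an inverse on the degrees $\ell\geq3$ which is bounded on every $H^k(\Sp)$. By the hypothesis on $X_0$, we can thus find $A=\Oc_\vartheta(\eps\mu^C)$ such that $Y=-X_0-Z(A)$ satisfies $\partial_zY^\Psi|_{z=0}=0$. Note that $Y^m,Y^n=\Oc_\vartheta(\eps)$ and $Y^\Psi=\Oc_\vartheta(\eps\mu^C)$.

We now arrange \eqref{target} with $Y_2=(Y^m,Y^n,0)$ and $Y_3=(0,0,Y^\Psi)$, using four groups of pulses. Below, $C_0$ is a large constant, so that all square roots are $\Oc(\eps^{1/2})$.

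\emph{The mass aspect.} For each $l$, take the pulse $c(f_l,0)$ with
\[f_l=\zeta_l\Big(\frac{2I}{\chi_2^2TK^2}\Big)^{1/2}(C_0\eps+Y^m)^{1/2}.\]
By Lemma \ref{lem:values}(a), these pulses contribute $(Y^m,0,0)$ to $Y_2$.

\emph{The angular momentum aspect.} Write $Y^n=\sum\zeta_l^2v_l\,d\theta_l$ as in \eqref{frames}, and set
\[f_l^\pm=\zeta_l\Big(\frac I{\chi_2^2TK^{3/2}}\Big)^{1/2}(C_0\eps\mp\tfrac12v_l)^{1/2}.\]
Take the pulses $c(f_l^\pm,\pm1)$, together with the complements of the pulses $c(f_l^\pm,0)$. By Lemmas \ref{lem:values}(a) and \ref{lem:comp}, they contribute $(0,Y^n,0)$ to $Y_2$.

\emph{The ingoing field.} By Remark \ref{rmk:inverse}, $Y^\Psi=\Mc F$ with $F=\Oc_\vartheta(\eps\mu^C)$. By \eqref{frames} and Lemma \ref{lem:class}(b), up to a negligible term,
\[Y^\Psi=\sum_l\sum_{0\leq\tau\leq\mu^{\vartheta'}}\zeta_l^3\,\Mc\im(F_{l\tau}e^{i\tau z})\,\ep^l,\qquad F_{l\tau}=\Oc(\eps\mu^C).\]
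With this value of $C$, let $a_*^3=\eps\mu^CI/(TK)$. For each $(l,\tau)$, take the pulse of Lemma \ref{lem:values}(b) of size $a_*$ with
\[b^2=\frac{2\tau}{1+2^{-1/2}},\qquad f=\frac{I\zeta_lF_{l\tau}}{2\Lambda\chi_3^2TKa_*^2}=\Oc(a_*),\]
together with its complement. These pulses give $Y_3$ and contribute nothing to $Y_2$.

\emph{The total mass.} Take the pulse $c(a\zeta_1,0)$ together with its complement. These contribute nothing to $Y_2$ or $Y_3$.

We have used $O(\mu^4)$ pulses, and we complete the list with zeros. Their errors add up to $\Oc(\eps\mu^CT)$, so \eqref{target} holds. Let $c^a$ be the shear \eqref{train}. Since $X_0+Z(A)+Y_2+Y_3=0$, Lemma \ref{lem:sum} gives part (b), provided that $p\geq C+2$.

The pointwise bounds in (a) follow from \eqref{train}. For large $p$, the pulses in the first three groups have size $\eps^{1/3}$. So the integral in (a) is $O(\eps^{2/3}K^2)$ for $a=0$. For $a=\eps^{3/10}$, it is at least a constant times $\eps^{3/5}K^2T/I$. This proves (a) for large $N_0$ and $\mu$. \qed

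\section{Proof of Theorem \ref{thm1}}\label{sec:proof}

In Section \ref{sec:step}, we transfer Proposition \ref{prop:train} to exact solutions. The constants in the class $\Oc$ deteriorate at each step, so a step can be repeated only finitely many times with the same $\mu$. In Section \ref{sec:iter}, we restore the constants by increasing $\mu$, and we pass to the limit.

\subsection{One step}\label{sec:step}
For a solution given by Proposition \ref{prop:exist}, we define the \emph{defect}
\[\mathring X(s)=(m-M(s),n,\Psi)(s).\]
Let $S$ be a standard smoothing operator at the scale $K^{-2}$ for tensors on $\R\times\Sp$. Thus
\[\|Sf\|_{C^k}\lesssim_kK^{2k}\|f\|_{C^0},\qquad\|f-Sf\|_{C^k}\lesssim_jK^{2(k-j)}\|f\|_{C^j}\quad(j\geq k).\]
Fix $\wt\chi\in C_c^\infty((0,1))$ equal to $1$ on $[\frac18,\frac78]$. Let $\Gamma_k$ be any constants, independent of $\mu$, such that
\begin{equation}\label{Gamma}
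\|\wt\chi(s/T)Sf\|_{C^k}\leq\Gamma_kK^{2k}\|f\|_{C^0}\qquad\text{for all }f\text{ and }k.
\end{equation}
They remain fixed during the iteration.

\begin{prop}\label{prop:step}
Let $c$ be supported in $0<s<s_0$, where $s_0\leq z_0-T$. Suppose that
\[\|c\|_{C^{k_1}}\leq\epsilon_0,\qquad\|c\|_{C^k}\leq\Gamma_kK^{2k}\ \text{ for all }k,\qquad\mathring X(s_0)=\Oc_\vartheta(\eps).\]
If $\mu$ is large, there is a tensor $c'$ supported in $s_0<s<s_0+T$, with $\|c'\|_{C^k}\leq\Gamma_k\eps^{1/4}K^{2k}$ for all $k$, such that the solution with shear $c+c'$ satisfies
\[\mathring X(s_0+T)=\Oc_{\vartheta'}(\eps\mu^{-2}),\qquad M(s_0+T)=M(s_0)+\eps^{3/5}(1-\mu^{-3/5}).\]
\end{prop}
\begin{proof}
Take $M=M(s_0)$ and $X_0=\mathring X(s_0)$. By Lemma \ref{lem:np}, Proposition \ref{prop:train} applies. In the translated time, set $c'=\wt\chi(s/T)Sc^a$. The bounds for $c'$ follow from \eqref{Gamma}. Since the supports are disjoint and $N_0$ is large, we have $\|c+c'\|_{C^{k_1}}\leq\epsilon_0$. Moreover, $c'-c^a$ is smaller than every power of $\mu^{-1}$ in every $C^k$. By \eqref{massloss}, Proposition \ref{prop:train}(a), and the intermediate value theorem, we can choose $a$ so that the mass has the required value.

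Let $X$ be the exact solution with shear $c+c'$, and put $\lambda=K^{2\nu}$. Proposition \ref{prop:exist} gives $X(s_0)=X_0$ and $\|X\|_k\lesssim_k\lambda^k$. For any $j>5k_2$, Proposition \ref{prop:train}(b) provides an $\wt X$ which solves \eqref{sys} with shear $c'$ up to $O(\lambda^{-j})$. If $N_0$ is large, then
\[\|(\wt X,c',\partial_sc')\|_{k_2}\lesssim\eps^{1/4}K^C\ll\lambda^{-3k_2}.\]
Hence $\|X-\wt X\|_0\lesssim\lambda^{-j}$ by Lemma \ref{lem:stab}. The lower bound on $\mu$ needed here may depend on $j$, but the remaining values of $\mu$ are covered by enlarging the constant. By \eqref{interp}, $\|X-\wt X\|_k\lesssim\lambda^{k-j/2}$. Given $k$, we choose $j$ so that this is at most $\eps\mu^{-2}$. The estimate for the defect now follows from that for $\wt X(T)$, after we subtract the mean of the first component.
\end{proof}

\subsection{The iteration}\label{sec:iter}
\begin{defn}
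Fix $M_-$. A pair $(c,s_0)$ is \emph{$(\mu,N)$-admissible} if:
\begin{enumerate}[\rm(i)]
\item $c$ is supported in $0<s<s_0$, $s_0\leq z_0-\mu^{-1}$, and $\|c\|_{C^{k_1}}\leq\epsilon_0$;
\item $\|c\|_{C^k}\leq\Gamma_k\mu^{k/(4\nu)}$ for all $k$;
\item $\|\mathring X(s_0)\|_0\leq\mu^{-N}$ and $M(s_0)=M_--\mu^{-3N/5}$.
\end{enumerate}
\end{defn}

This definition contains no unspecified constants. Set $P=32p\nu$.

\begin{lem}\label{lem:outer}
For each integer $N\geq N_0$, there is a $\mu_N\geq2$, independent of $M_-$, with the following property. Let $(c,s_0)$ be $(\mu,N)$-admissible with $\mu\geq\mu_N$, and let $N'\in\{N,N+1\}$. Then there is a $(\mu^P,N')$-admissible pair $(c+c',s_0')$ such that $c'$ is supported in $s_0<s<s_0'$, and
\begin{equation}\label{increment}
s_0'-s_0\leq\tfrac12\mu^{-1},\qquad\|c'\|_{C^k}\leq\Gamma_k\mu^{-N/4+8pk}\quad\text{for all }k.
\end{equation}
\end{lem}
\begin{proof}
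By (ii) and Proposition \ref{prop:exist}(c), we have $\|\mathring X(s_0)\|_j\lesssim_j\mu^{j/4}$. Combine this with (iii) and \eqref{interp}, taking $j\geq\max\{4N,k\}$. We get
\[\|\mathring X(s_0)\|_k\lesssim\mu^{-N+Nk/j+k/4}\leq\mu^{-N+k/2}.\]
So $\mathring X(s_0)=\Oc_{1/2}(\mu^{-N})$, with constants depending only on $N$ and the $\Gamma_k$.

Apply Proposition \ref{prop:step} successively with the exponents $N,N+1,\dots,PN'-1$. The number of steps is bounded in terms of $N$, and $\vartheta$ stays below $1$. So all the steps are allowed if $\mu\geq\mu_N$, and their total length is at most $\frac12\mu^{-1}$. The corrections have disjoint supports, and $K^2=\mu^{8p}=(\mu^P)^{1/(4\nu)}$. This gives \eqref{increment}, as well as (i) and (ii) for the new pair. The final defect is $O(\mu^{-PN'-1})$, and the mass increments telescope to the final mass $M_--\mu^{-3PN'/5}$. This gives (iii).
\end{proof}

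\begin{prop}\label{prop:complete}
Let $(c,s_0)$ be $(\mu,N)$-admissible with $N\geq N_0$ and $\mu\geq\mu_N$. Then there is a metric as in Theorem \ref{thm1}, with $R=1/z_0$ and $d\leq s_0+\mu^{-1}$, whose shear equals $c$ for $s\leq s_0$. If $32pk<N$, then the $C^k$ norm of this shear on $s\geq s_0$ is at most $\Gamma_k\mu^{-N/4+8pk}$.
\end{prop}
\begin{proof}
We apply Lemma \ref{lem:outer} repeatedly. At each stage, we take $N'=N+1$ if $\mu^P\geq\mu_{N+1}$, and $N'=N$ otherwise. The hypothesis of the lemma is preserved. The successive values of $\mu$ tend to infinity, and therefore so do those of $N$.

By \eqref{increment}, the endpoints $s_j$ increase to some $d<s_0+\mu^{-1}\leq z_0$. The shears converge in every $C^k$ to a smooth tensor $c_\infty$ supported in $[0,d]$, which obeys the stated bound. Let $g$ be the solution with shear $c_\infty$. By Proposition \ref{prop:exist}(a), it agrees with the $j$th solution for $s\leq s_j$. By (iii) and continuity,
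\[(m,n,\Psi)(d)=(M_-,0,0)\qquad\text{for }0\leq z\leq z_0.\]
Since $c_\infty$ vanishes to infinite order at $s=d$, repeated differentiation of \eqref{sys} with $M=M_-$ shows that all $s$-derivatives of $X$ vanish there. So we may continue $g$ smoothly by $g_{M_-}$ for $s\geq d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose first that $M_--M_+$ is small. Define $\mu$ by $M_--M_+=\mu^{-3N_0/5}$. Then the pair $(0,z_0/2)$ is $(\mu,N_0)$-admissible, and Proposition \ref{prop:complete} applies.

The problem is invariant under translations in $u$, and under the scaling which multiplies $u,r,c$ and the masses by the same positive number. If $M_+=0$, scaling gives every $M_->0$. If $M_+>0$, choose $j$ so large that the theorem holds for the masses $\lambda M_+$ and $M_+$, where $\lambda=(M_-/M_+)^{1/j}$. Scale this solution by $1,\lambda,\dots,\lambda^{j-1}$, and translate the copies so that each transition ends before the previous one begins. Consecutive copies share a Schwarzschild region, so they fit together for large $r$.
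\end{proof}

\section{Corollaries of the construction}\label{sec:cor}

We now take $M_+=0$ and deduce the remaining theorems from Proposition \ref{prop:complete}.

\subsection{Proof of Theorem \ref{thm2}}
After a fixed scaling, the interval $-1<u<0$ becomes $0<s<s_0$ with $s_0=z_0/2$. This changes $\epsilon$ only by a constant factor. Enlarge the constants in \eqref{Gamma} so that $\Gamma_j\geq\|c_0\|_{C^j}$ for all $j$. Choose $N\geq N_0$ with $N>32pk$. Then choose $\mu\geq\max\{\mu_N,2/z_0\}$ such that $\mu^{-1}$ and $\Gamma_k\mu^{-N/4+8pk}$ are less than $\epsilon$.

By Proposition \ref{prop:exist}(b), for small $|\eta|$ the pair $(\eta c_0,s_0)$ is $(\mu,N)$-admissible, provided that we define $M_-=M(s_0)+\mu^{-3N/5}$. We may also assume that $\|\eta c_0\|_{C^k}\leq\epsilon$. Proposition \ref{prop:complete} gives the required metric. \qed

\subsection{Proof of Theorem \ref{thm3}}
Apply Theorem \ref{thm2} with $c_0=0$, $k=3$, and a small $\epsilon$. Use the coordinates $t=u+r$ and $x=r\omega$, and take $t_0>R$. For $t\geq t_0$, the set $r\leq R$ lies in $u>0$. So the metric extends to $[t_0,\infty)\times\R^3$ as the Minkowski metric there.

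In the shell $-d\leq u\leq0$, the Cartesian components of $g$ differ from those of the Minkowski metric by $r^{-1}\mathbf h(u,\omega)+O(r^{-2})$, and this expansion can be differentiated. Here $\mathbf h$ is linear in $m$, $c$ and $\dv c$. By \eqref{meq}, $|\partial_u\mathbf h|\leq C\epsilon$ with an absolute constant $C$. Outside the shell, the metric is flat or Schwarzschild. Since $r\geq t$ wherever $g$ is not flat, the Christoffel symbols are bounded everywhere by $C\epsilon t^{-1}+O(t^{-2})$.

For large $t_0$, the metric is uniformly close to the Minkowski metric. Then the slices $t=\mathrm{const}$ are spacelike, and $|dx/dt|\leq2$ on causal curves. So these slices are Cauchy hypersurfaces, and $t\to\infty$ on every future inextendible causal geodesic. Let a dot denote differentiation in its affine parameter. If $\epsilon$ is small and $t_0$ is large, the geodesic equation gives
\[\Big|\frac d{dt}\log\dot t\Big|\leq\frac1t.\]
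Hence $\dot t\lesssim t$, and the affine length $\int dt/\dot t$ is infinite. A final scaling makes $M_-=M$. \qed

\end{document}
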